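\documentclass[aps,amsfonts,nofootinbib,preprint]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{Holonomy and Non-Perturbative Infrared Factorization in Lattice Quantum Electrodynamics with Fermion Loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the infrared divergence of a charged vertex function is exactly that of the phase accumulated along the classical trajectories of its legs. The setting is four-dimensional lattice QED with a massless photon and dynamical Wilson electrons of any positive mass, at small fixed charge. The external charges are heavy particles that recoil, taken in Euclidean kinematics.

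The electron determinant is kept in full, and the result concerns the functional integral itself, not its perturbation series. For any number of legs and soft photons, the vertex divided by the expectation of the holonomy has a finite, nonzero limit. The infrared exponent is exactly $(\alpha_R/\pi)(\phi\cot\phi-1)$, with the renormalized charge and the angle between the renormalized velocities. Light-by-light scattering gives no further correction. As an application, we obtain the Coulomb enhancement of the exponent near the pair threshold.
\end{abstract}
\maketitle

\section{Introduction}

A charge that changes its velocity disturbs the electromagnetic field at every wavelength. If the process is followed for a time $L$, each scale below $L$ contributes equally, and the one-loop vertex contains a multiple of $\ln L$. The exact normalized form factor is expected to behave as
\begin{equation}
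\mathsf F_L\simeq c\,L^{-\beta(\phi)},\qquad
\beta(\phi)=\frac{\alpha_R}{\pi}\,(\phi\cot\phi-1). \label{law}
\end{equation}
Here $\alpha_R$ is the renormalized fine-structure constant and $\phi$ is the Euclidean deflection angle.

This picture goes back to Bloch and Nordsieck \cite{BN}. It was developed order by order in \cite{YFS,Weinberg,GY}, expressed through dressed states in \cite{Chung,KF}, and related to cusped Wilson lines in \cite{KR}. That $\beta$ is one-loop exact when all charges are massive is usually argued from the soft-photon theorems; see \cite{SW} for a recent account. Gamboa \cite{Gamboa} proposed that phases accumulated by the incoming and outgoing states cancel the divergence of the vertex non-perturbatively. The support given there consists of leading logarithms through three loops and their extrapolation, with the phase identified with the eikonal integral.

The rigorous results beyond perturbation theory that we know of are of two kinds. Dressed one-electron states have been constructed in non-relativistic QED \cite{CFP,HS}, where the charge recoils but there are no fermion loops. Dimock and Hurd \cite{DH} included loops of fermions of large mass and showed that the effective photon interaction flows to a free field, which is a statement about the neutral sector. A proof of (\ref{law}) must treat both effects together. The photon field is not Gaussian, it is strongly distorted along the whole world line, and that line fluctuates under a long-range self-interaction.

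We prove (\ref{law}) with both effects present. We also prove that division by the expectation of the accumulated phase leaves a convergent amplitude, for any number of charged legs and soft photons. To our knowledge this is the first non-perturbative proof of soft factorization that includes dynamical fermions. The lattice spacing is fixed, the charge is small, and the external particles have the heavy-particle action of lattice non-relativistic QED.

Section II constructs the theory and determines the photon propagator in the presence of an arbitrary line current. Section III states the factorization theorem, controls the recoil, and proves the cancellation. Section IV applies the theorem to the form factor and the pair threshold, and Section V discusses its scope.

\section{Lattice QED in the Functional Formalism and the Holonomy}

Let $A$ be a real 1-form on $\Z^4$. We write $d$ for the lattice exterior derivative, $d^*$ for its adjoint, $\nabla$ for any lattice difference, and $(\cdot,\cdot)$ for the bilinear pairing. Component indices are suppressed. Let $\mu_\lambda$ be the Feynman-gauge Gaussian measure with covariance $G_\lambda=(-\Delta+\lambda^2)^{-1}$, and put $G=G_0$.

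There are $N_f$ Wilson electrons of mass $m_e>0$ and charge $e>0$. Their hopping parameter is $\kappa=1/(2m_e+8)<1/8$, and their hopping operator is
\[
H=\sum_\mu\big[(1-\gamma_\mu)T_\mu+(1+\gamma_\mu)T_\mu^{-1}\big],\qquad
(T_\mu\Psi)(x)=e^{ieA_\mu(x)}\Psi(x+\hat\mu).
\]
With $H_\Lambda$ the restriction of $H$ to a finite box $\Lambda$, the generating functional is
\begin{equation}
W(J)=\lim_{\lambda\downarrow0}\ \lim_{\Lambda\uparrow\Z^4}
\frac{\int d\mu_\lambda\,\det(1-\kappa H_\Lambda)^{N_f}\,e^{ie(A,J)}}
{\int d\mu_\lambda\,\det(1-\kappa H_\Lambda)^{N_f}}. \label{W}
\end{equation}
If $J$ is the unit current along a path, $e(A,J)$ is the geometric phase of a charge carried along it \cite{Berry}, and $W(J)$ is the expectation of the holonomy.

For complex currents of finite support we use the norm
\[
\|J\|=\sup_{x,\ R\ge1}\ \frac1R\sum_{|y-x|\le R}|J(y)| .
\]
It is bounded, independently of the length, for paths that advance in time with bounded speed. Put $h_a(x)=(1+|x|)^{-a}$ and fix $\varepsilon=1/100$. On $\Z^4$,
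\begin{equation}
h_a*h_b\le C h_{a+b-4}\quad(a,b<4<a+b),\qquad
h_a*|J|\le C\|J\|\quad(a>1). \label{conv}
\end{equation}

\begin{proposition}\label{prop}
Given $m_e,N_f$ and $M$, there are $e_0,C>0$ such that the following holds for $e\le e_0$ and $\|J\|<M$. The limit (\ref{W}) exists. It is holomorphic, even, translation invariant and nowhere zero, and it is positive for real $J$. Define
\[
\cC_J(x,y)=-\frac1{e^2}\,\frac{\partial^2\ln W(J)}{\partial J(x)\,\partial J(y)} .
\]
\begin{enumerate}
\item[(a)] For $i,l\in\{0,1\}$, $\ |\nabla_x^i\nabla_y^l\,\cC_J(x,y)|\le Ch_{2+i+l-3\varepsilon}(x-y)$.
\item[(b)] There is a real $Z=1+O(e^2)$, independent of $J$, such that for $x\neq y$
\[
|\cC_J(x,y)-D(x-y)|\le C|x-y|^{-21/10},\qquad
D_{\mu\nu}(x)=\frac{Z\delta_{\mu\nu}}{4\pi^2x^2}+\frac{1-Z}{16\pi^2}\,\partial_\mu\partial_\nu\ln x^2 .
\]
\item[(c)] For fixed $x,y$, the supremum of $|\cC_J(x,y)-\cC_{J'}(x,y)|$ over currents of norm less than $M$ that agree within distance $R$ of the origin tends to $0$ as $R\to\infty$.
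\end{enumerate}
\end{proposition}

The Fourier transform of $D$ is $Z/k^2$ on transverse fields and $1/k^2$ on longitudinal ones. We therefore set
\[
\alpha=e^2/4\pi,\qquad \alpha_R=Z\alpha .
\]

The rest of this section proves Proposition \ref{prop}. Langevin dynamics and homogenization were applied to gradient fields in \cite{FS,NS}. Conlon and Spencer \cite{CS} used weighted singular integrals to control exponentials of such fields. Complexifying the Langevin equation is an idea of Parisi \cite{Parisi}.

\subsection{The Effective Action}

The determinant equals $\exp(-\sum_{x\in\Lambda}\sum_{n\ge1}U_{x,n})$, where
\[
U_{x,n}(A)=N_f\,\frac{\kappa^n}{n}\operatorname{tr}H_\Lambda^n(x,x).
\]
This function is entire and gauge invariant, and it depends only on $A$ in the cube of radius $n$ about $x$. It is real for real $A$ by $\gamma_5$-hermiticity, and even by charge conjugation.

Choose $b>0$ with $8\kappa e^{2b}<1$. Since $(1\pm\gamma_\mu)/2$ are complementary orthogonal projections, $\|H\|\le8e^{2b}$ when $\sup|\mathrm{Im}\,eA|\le2b$. In that region $|U_{x,n}|\le C\exp(-cn)$.

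For a 2-form $F$ on the cube, let $\mathsf RF$ be its axial-gauge potential, obtained by summing $F$ along coordinate lines from $x$. Then $\|\mathsf RF\|_\infty\le Cn\|F\|_\infty$, and $\mathsf R\,dA$ is gauge equivalent to $A$. Let $u_{x,n}(F)$ be $U_{x,n}(\mathsf RF)$, averaged over the axial gauges related by hypercubic symmetry. Thus $u_{x,n}(dA)=U_{x,n}(A)$.

Consider a point $F+d\psi$ with $F$ real and $\sup|e\psi|\le b$. By gauge invariance and Cauchy's estimate, the derivatives of $u_{x,n}$ of order $l\le3$ there are at most $C(en)^l\exp(-cn)$. Let $j(F)$ and $a(F)$ be the gradient and the Hessian of $\sum u_{x,n}$. At such points,
\begin{equation}
|j|\le Ce,\qquad |a_{yy'}|\le Ce^2\exp(-c|y-y'|),\qquad
\Big|\frac{\partial a_{yy'}}{\partial F_{y''}}\Big|\le C\exp(-c|y-y'|-c|y-y''|). \label{small}
\end{equation}
These bounds are uniform in $\Lambda$. As $\Lambda\uparrow\Z^4$ each entry converges, uniformly in the field, and the limits are covariant under all lattice symmetries.

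We call a kernel \emph{small} if it obeys the middle bound in (\ref{small}). It may be complex and may depend on an additional time variable.

\subsection{Weighted Estimates}

Let $t$ be a Langevin time, $z=(x,t)$, and $\br z=1+|x|+|t|^{1/2}$. The set $\br z\le R$ has volume $O(R^6)$. For $0\le\lambda\le1$ define
\[
\cG_\lambda f(t)=\int_0^\infty e^{s(\Delta-\lambda^2)}f(t-s)\,ds,\qquad K_\lambda=d\,\cG_\lambda d^* .
\]
By the standard heat-kernel bound, the kernel of $\nabla^l\cG_\lambda$ is at most $C\br z^{-4-l}e^{-\lambda^2t}\mathbf 1_{t\ge0}$. Its time integral is therefore at most $Ch_{2+l}$. The Fourier multiplier of $K_\lambda$ is
\begin{equation}
\hat K_\lambda(\omega,k)=\frac{d(k)d(k)^*}{i\omega+\lambda^2+\hat k^2},\qquad
\hat k^2=\sum_\mu4\sin^2\frac{k_\mu}2, \label{mult}
\end{equation}
with $\hat K_0(0,0)=0$. It satisfies the conditions of the Marcinkiewicz multiplier theorem uniformly in $\lambda$. Hence $K_\lambda$ is bounded on $L^r(\Z^4\times\R)$ for each $1<r<\infty$, uniformly in $\lambda$.

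\begin{lemma}\label{wt}
Let $a,a_1,a_2,\dots$ be small, and let $n\ge0$.
\begin{enumerate}
\item[(i)] If $|f(x,t)|\le g(x)$ for all $t$, then
$|K_\lambda a_n\cdots K_\lambda a_1K_\lambda f|\le C(Ce^2)^n\,h_{4-\varepsilon}*g$.
\item[(ii)] For $\lambda>0$, let $\mathcal B_\lambda$ be the space with norm $\|(1+\lambda\br z)^{-1}f\|_{12}$. Then $K_\lambda$ is bounded on $\mathcal B_\lambda$ uniformly in $\lambda$, and
$|(K_\lambda a)^nf|\le(Ce^2)^n\lambda^{-1/2}\sup|f|$.
\end{enumerate}
\end{lemma}

Part (i) is a parabolic version of an estimate of Bourgain \cite{Bourgain}. We prove it by Stein's commutator argument \cite{Stein}.

\begin{proof}
(i) Choose $r>1$ so close to $1$ that $\theta=4-\varepsilon+2/r$ is less than $6/r$. Let $r'$ be the dual exponent. The kernel of $\br z^{-\theta}K_\lambda\br z^{\theta}-K_\lambda$ is at most
\[
C\br{z-z'}^{-6}\,\big|(\br{z'}/\br z)^\theta-1\big| .
\]
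Restrict it to $\br z\sim2^i$ and $\br{z'}\sim2^l$. If $|i-l|\le2$, it is at most $C2^{-i}\br{z-z'}^{-5}$, so its norm on $L^r$ is $O(1)$. If $l<i-2$, H\"older's inequality bounds the norm by $C2^{-6(i-l)/r'}$. If $l>i+2$, it bounds the norm by $C2^{-(l-i)(6/r-\theta)}$.

Summing over the blocks shows that $K_\lambda$ is bounded for the norm $\|\br z^{-\theta}f\|_r$. A small kernel has norm at most $Ce^2$ on the same space. Since $(6-\theta)r'>6$, H\"older's inequality also gives $|K_\lambda f(0)|\le C\|\br z^{-\theta}f\|_r$.

If $f$ is supported on $\{y\}\times\R$ and $|f|\le1$, then $\|\br z^{-\theta}f\|_r\le Ch_{\theta-2/r}(y)=Ch_{4-\varepsilon}(y)$. Sum over $y$ and translate the origin to obtain (i).

(ii) For this weight the commutator kernel is dominated by convolution with $C\lambda\br z^{-5}e^{-\lambda^2t}\mathbf 1_{t\ge0}$. This function is bounded in $L^1\cap L^\infty$, uniformly in $\lambda$. That proves boundedness on $\mathcal B_\lambda$. With H\"older's inequality it also gives $|K_\lambda f(0)|\le C\|f\|_{\mathcal B_\lambda}$. Finally, $\|1\|_{\mathcal B_\lambda}\le C\lambda^{-6/12}$.
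\end{proof}

From now on $e$ is small enough for the geometric series in Lemma \ref{wt} to converge. An inverse such as $(1+Ka)^{-1}$ denotes its Neumann series.

\subsection{The Field of a Line Current}

\emph{The vacuum.} Let $\xi$ be white noise on a probability space $\Omega$. For finite $\Lambda$ and $\lambda>0$, the measure in (\ref{W}) is invariant for the Langevin equation
\[
\partial_tA=(\Delta-\lambda^2)A-d^*j(dA)+\sqrt2\,\xi .
\]
The field strength $F=dA$ of the stationary process satisfies
\begin{equation}
F=\sqrt2\,d\,\cG_\lambda\xi-K_\lambda\, j(F). \label{F}
\end{equation}
The first term lies in $\mathcal B_\lambda$ almost surely. By Lemma \ref{wt}(ii), the right side is a contraction on the real fields in $\mathcal B_\lambda$, also for $\Lambda=\Z^4$. So the solution is unique, and it converges in $\mathcal B_\lambda$ as $\Lambda\uparrow\Z^4$. The limit is a translation-covariant function of $\xi$.

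Identify such stationary fields with their values at the origin, which lie in $L^2(\Omega)$. In the joint spectral representation of the translations, $K_\lambda$ multiplies by (\ref{mult}). It has norm at most $1$ and converges strongly to $K_0$. The Gaussian term in (\ref{F}) converges as well, and $j$ has Lipschitz constant $Ce^2$. Hence $F$ converges in $L^2(\Omega)$ as $\lambda\downarrow0$.

\emph{The source.} Given a real field $F(x,t)$, we solve
\begin{equation}
\psi=ieG_\lambda J-\cG_\lambda d^*\big[j(F+d\psi)-j(F)\big] \label{psi}
\end{equation}
by iteration from $\psi^0=0$. As long as the iterates satisfy $\sup|e\psi^n|\le b$, we have
\[
d(\psi^{n+1}-\psi^n)=-K_\lambda a_n\,d(\psi^n-\psi^{n-1}),
\]
where $a_n$ is an averaged Hessian and hence small. Lemma \ref{wt}(i) and (\ref{conv}) give
\begin{align*}
|d(\psi^{n+1}-\psi^n)|&\le Ce\,(Ce^2)^n\,h_{3-\varepsilon}*|J|,\\
|\psi^{n+1}-\psi^n|&\le Ce\,(Ce^2)^n\,h_{2-\varepsilon}*|J|\le CMe\,(Ce^2)^n .
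\end{align*}
For small $e$ the condition $\sup|e\psi^n|\le b$ is therefore preserved. The iterates converge uniformly to a bounded solution $\psi_J$, which is holomorphic in $J$.

Take $\Lambda$ finite, $\lambda>0$ and $ieJ$ real. Adding the drift $ieJ$ to the Langevin equation tilts its invariant measure by $e^{ie(A,J)}$. By uniqueness in $\mathcal B_\lambda$, the new stationary process is $A+\psi_J$. Since $\E A=0$, the regularized functional satisfies
\begin{equation}
\frac{\partial W}{\partial J(x)}=ie\,W(J)\,\E\psi_J(x,0). \label{dW}
\end{equation}
Both sides are holomorphic on the convex set of currents with a given finite support and $\|J\|<M$. So (\ref{dW}) holds throughout that set. Integrating along a ray,
\[
W(J)=\exp\Big[ie\int_0^1(J,\E\psi_{sJ})\,ds\Big]\ne0 .
\]

As $\Lambda\uparrow\Z^4$ and then $\lambda\downarrow0$, each iterate $\psi^n$ converges in probability, by induction and dominated convergence. The bounds above are uniform, so the limit (\ref{W}) exists and the last two formulas persist. For real $J$ the function $W$ is real, by evenness of the measure. It is then positive, because it does not vanish on the ray from $0$. From now on $\Lambda=\Z^4$, and $\cG$ and $K$ without a subscript have $\lambda=0$.

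\emph{Proof of (a) and (c).} Put $a_J=a(F+d\psi_J)$. Differentiating (\ref{psi}) and (\ref{dW}) gives
\begin{equation}
\cC_J(\cdot,y)=G\delta_y-\E\,\cG d^*a_J(1+Ka_J)^{-1}dG\delta_y . \label{C}
\end{equation}
Apply $\nabla_x^i\nabla_y^l$. By Lemma \ref{wt}(i) the second term is at most $Ch_{3+i}*h_{4-\varepsilon}*h_{3+l}$. Using $h_4\le h_{4-\varepsilon}$ and (\ref{conv}), we obtain (a).

Subtracting two copies of (\ref{psi}) gives $|d\psi_J-d\psi_{J'}|\le Ch_{3-\varepsilon}*|J-J'|$. We also have
\begin{equation}
a(1+Ka)^{-1}-a'(1+Ka')^{-1}=(1+aK)^{-1}(a-a')(1+Ka')^{-1}. \label{res}
\end{equation}
With the last bound in (\ref{small}), these yield
\begin{equation}
|\cC_J-\cC_{J'}|(x,y)\le C\sum_{x'}h_{3-\varepsilon}(x-x')\,h_{3-\varepsilon}(x'-y)\,
\big(h_{3-\varepsilon}*|J-J'|\big)(x'). \label{diff}
\end{equation}
The product of the first two factors is summable, and the third is bounded. In the situation of (c), the third is $O(R^{-2+\varepsilon})$ for $|x'|\le R/2$. This proves (c).

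Now take $J'=0$. The sum of $h_{3-\varepsilon}*|J|$ over any ball of radius $R\ge1$ is at most $CR^{2+\varepsilon}$. Summing (\ref{diff}) over dyadic shells about $x$ and $y$ gives
\[
|\cC_J-\cC_0|(x,y)\le Ch_{3-\varepsilon}(x-y).
\]
It therefore suffices to prove (b) for $J=0$.

\subsection{Charge Renormalization}

\emph{The polarization tensor.} The kernel $a=a(F)$ is stationary. Consider fields of the form $e^{ik\cdot x}$ times a stationary field. On them, $a$ and $K_\eta$ act as operators $a_k$ and $K_{k,\eta}$ on $L^2(\Omega)$. Here $\eta$ is an auxiliary mass that does not enter $F$. We have $\|a_k\|\le Ce^2$ and $\|a_k-a_0\|\le C|k|$. The operator $K_{k,\eta}$ multiplies by $\hat K_\eta(\omega,k'+k)$, where $(\omega,k')$ are the spectral variables.

With $P=1-\E$, define a matrix on constant 2-forms by
\[
\Pi(k,\eta)=\E\big[a_k(1+K_{k,\eta}Pa_k)^{-1}1\big].
\]
The Fourier transform of (\ref{C}) at $J=0$ is $\hat k^{-2}-\hat k^{-4}d(k)^*(\E q)\,d(k)$, where $q=a_k(1+K_{k,0}a_k)^{-1}1$. To justify this, replace $K$ by $K_\eta$ in each Neumann term, so that its kernel is absolutely integrable, and let $\eta\downarrow0$ by dominated convergence.

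Splitting $q=\E q+Pq$ gives $\E q=\Pi(k,0)\,[1-\hat K_0(0,k)\,\E q]$. This is the Feshbach reduction used in \cite{Bourgain}. It follows that
\begin{equation}
\hat\cC_0(k)=\big[\hat k^2+d(k)^*\,\Pi(k,0)\,d(k)\big]^{-1}. \label{Dyson}
\end{equation}

\emph{Continuity at zero momentum.} For $0<\eta\le1$ put $q_\eta=a(1+K_\eta a)^{-1}1$. Since $K_\eta$ annihilates constants, $\Pi(0,\eta)=\E q_\eta$. We bound the fluctuations of $q_\eta$ through its sensitivity to the noise, as in quantitative homogenization \cite{GO}.

Restore $\lambda>0$ in (\ref{F}) for the moment, and shift $\xi$ by a function $\zeta\in L^2$. The kernel of $d\,\cG_\lambda$ is bounded in $L^{4/3}\cap L^2$. Young's inequality and the contraction in $L^4$ show that $F$ changes by at most $C\|\zeta\|_2$ in $L^4$. Lemma \ref{wt}(ii) gives $|(1+K_\eta a)^{-1}1|\le C\eta^{-1/2}$. By (\ref{res}), $q_\eta$ then changes by at most $C\eta^{-1/2}\|\zeta\|_2$ in $L^4$. The Gaussian Poincar\'e inequality yields, for each component and each deterministic $f$,
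\[
\operatorname{Var}\int f\,q_\eta\,dz\le C\eta^{-1}\|f\|_{4/3}^2 .
\]
This bound is uniform in $\lambda$. It passes to $\lambda=0$ because $q_\eta$ converges in $L^2(\Omega)$.

Let $\nu$ be the spectral measure of $Pq_\eta$, and put $\rho=|\omega|^{1/2}+|k'|$. Take for $f$ the normalized indicator of a box with spatial sides of order $1/r$ and time side of order $1/r^2$, such that $|\hat f|\ge1/2$ where $\rho\le r$. We find
\[
\nu(\rho\le r)\le C\eta^{-1}r^3\qquad(r\le1).
\]
The total mass of $\nu$ is bounded, so $\int\rho^{-2}d\nu\le C/\eta$.

For $|k|\le\eta$ and $0\le\eta'\le\eta$, formula (\ref{mult}) gives $|\hat K_{\eta'}(\omega,k'+k)-\hat K_\eta(\omega,k')|\le C\eta/\rho$. By the resolvent identity,
\[
|\Pi(k,\eta')-\Pi(0,\eta)|\le C|k|+C\|(K_{k,\eta'}-K_{0,\eta})Pq_\eta\|_{L^2(\Omega)}\le C\eta^{1/2}.
\]
Hence $\Pi(0,\eta)$ has a real limit $\Pi_0=O(e^2)$, and $\Pi(k,0)=\Pi_0+O(|k|^{1/2})$.

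The matrix $\Pi_0$ commutes with the hypercubic group. Coordinate reflections force it to be diagonal, and permutations force its entries to be equal. So it is a scalar. With $Z=1/(1+\Pi_0)$, equation (\ref{Dyson}) becomes
\begin{equation}
\hat\cC_0(k)=\hat D(k)+O(|k|^{-3/2}). \label{Chat}
\end{equation}

\emph{Return to position space.} Let $\chi$ be a Schwartz function whose Fourier transform is supported in the unit ball and equals $1$ at $0$. Put $\chi_\ell=\ell^{-4}\chi(\cdot/\ell)$ with $\ell=|x|^{6/7}$. By (\ref{Chat}), the lattice convolution $\cC_0*\chi_\ell$ and the continuum convolution $D*\chi_\ell$ differ by $O(\ell^{-5/2})$.

By the gradient bound in (a) and the rapid decay of $\chi$, the first differs from $\cC_0$ at $x$ by $O(\ell|x|^{-3+3\varepsilon})$. The same holds for $D$. The total error is $O(|x|^{-15/7+3\varepsilon})$, and $15/7-3\varepsilon>21/10$. This proves (b) and completes the proof of Proposition \ref{prop}.\qed

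\section{Dressed Vertex Functions}

\subsection{Infrared Divergences and Soft-Photon Emission}

A heavy charged particle advances by one unit of Euclidean time at each step. It makes a spatial jump $y$ with weight $w(y)>0$ and acquires the holonomy of the links that it crosses. For example, the weights
\[
w(0)=1-3/m_0,\qquad w(\pm\hat\imath)=1/(2m_0),\qquad m_0>3,
\]
give the leading-order lattice non-relativistic action with bare mass $m_0$ \cite{CL,TL}. Its propagator in a given field $A$ is the sum over these paths.

Consider $N$ distinguishable legs of duration $L$ that meet at the origin. We read each leg outward from the vertex. Leg $i$ is specified by:
\begin{itemize}
\item a sign $\sigma_i$, equal to $+1$ if it is outgoing and $-1$ if it is incoming;
\item a finite set of steps $S_i\subset\{\sigma_i\}\times\Z^3$, with a fixed lattice path for each step;
\item an outward charge $q_i=\pm1$, subject to $\sum_iq_i=0$;
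\item positive weights $\tilde w_i(s)=w_i(s)\exp(\sigma_i\,p_i\cdot\mathbf s)$, where $\mathbf s$ is the spatial part of $s$ and $p_i\in\R^3$.
\end{itemize}
The exponential projects onto an imaginary spatial momentum. This is what we mean by Euclidean kinematics.

Steps $s_1,\dots,s_L$ determine positions $X_n=s_1+\dots+s_n$ and a current $J_i$, which is $q_i$ times the unit current along the path. The full propagator of the leg is
\[
\mathcal S_{i,L}=\sum_{s_1,\dots,s_L}\ \prod_n\tilde w_i(s_n)\;W(J_i).
\]
Its terms are positive by Proposition \ref{prop}. After normalization they define a probability measure $\mathbb P_{i,L}$.

Let $O$ be a function of the first few steps of the legs. It describes the vertex: for two legs, $O=1$ inserts the charge density and $O=\mathbf s_1$ inserts the spatial current. Soft photons are generated by a source $f_L(x)=L^{-3}f(x/L)$, where $f$ is a smooth complex 1-form on $\R^4$ with compact support. We assume $\|f_L\|\le1$ for all $L$, which holds for any sufficiently small multiple of a given $f$. The amputated vertex function is
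\begin{equation}
\Gamma_L[O,f]=\frac1{\prod_i\mathcal S_{i,L}}\ \sum_{\rm paths}\ \prod_{i,n}\tilde w_i(s^i_n)\;O\;W(J_1+\dots+J_N+f_L). \label{Gamma}
\end{equation}
The photon is massless, and $1/L$ is the only infrared cutoff.

Lemma \ref{recoil} below shows that the renormalized velocity $u_i=\lim_L\E_{i,L}X_L/L$ exists. Fix an infinite lattice path through the points $\lfloor nu_i\rfloor$, $n\ge0$, joining consecutive points by shortest paths. Let $\bar J_i$ be $q_i$ times the unit current along its first $L$ steps. The phase accumulated along these classical trajectories is $e(A,\sum_i\bar J_i)$. Its normalized expectation is
\begin{equation}
\cW_L[f]=\frac{W(\bar J_1+\dots+\bar J_N+f_L)}{\prod_iW(\bar J_i)} . \label{hol}
\end{equation}
The corresponding continuum current is $J_{\rm cl}(x)=\sum_iq_iu_i\int_0^1\delta(x-\tau u_i)\,d\tau$.

\begin{theorem}\label{main}
Given $m_e>0$, $N_f$ and the step sets with their paths, there are $e_0,C_0>0$, independent of the weights and momenta, with the following property. Let $0<e\le e_0$, and suppose that $|u_i-u_j|\ge C_0e$ for $i\ne j$. Define $\phi_{ij}\in[0,\pi)$ by $\cos\phi_{ij}=-u_i\cdot u_j/(|u_i||u_j|)$, and put
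\begin{equation}
B=-\sum_{i<j}q_iq_j\,\beta(\phi_{ij})+\frac{N(3\alpha_R-\alpha)}{4\pi}, \label{B}
\end{equation}
with $\beta$ as in (\ref{law}). Then there is a constant $c_0>0$ such that
\begin{equation}
\lim_{L\to\infty}L^{B}\,\cW_L[f]=c_0\exp\Big[-\frac{e^2}2(f,Df)-e^2(f,DJ_{\rm cl})\Big]. \label{soft}
\end{equation}
Moreover, the dressed vertex
\begin{equation}
\cM[O]=\lim_{L\to\infty}\frac{\Gamma_L[O,f]}{\cW_L[f]} \label{dressed}
\end{equation}
exists, is finite and does not depend on $f$. It satisfies $\cM[1]>0$.
\end{theorem}

The condition on the velocities is automatic for an incoming and an outgoing leg, since then $|u_i-u_j|\ge2$. The last term in (\ref{B}) is the wave-function renormalization of the legs in Feynman gauge.

\subsection{Recoil and Renormalized Velocities}

We use repeatedly the identity
\begin{equation}
\ln\frac{W(J+Q+Q')\,W(J)}{W(J+Q)\,W(J+Q')}
=-e^2\int_0^1\!\!\int_0^1\big(Q,\cC_{J+\tau Q+\tau'Q'}\,Q'\big)\,d\tau\,d\tau' . \label{mixed}
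\end{equation}
Every current that occurs will be a convex combination of sums of at most $N$ path currents and $f_L$. We fix $M$ in Proposition \ref{prop} accordingly.

\begin{lemma}\label{recoil}
For small $e$, the law of any fixed number of initial steps under $\mathbb P_{i,L}$ converges as $L\to\infty$. There is a vector $u_i$ such that $Y_n=X_n-nu_i$ satisfies
\begin{equation}
\mathbb P_{i,L}(|Y_n|\ge r)\le C\exp(-cr^2/n),\qquad 1\le n\le L. \label{tail}
\end{equation}
The constants do not depend on the weights. The vector $u_i$ differs by $O(e^2)$ from the mean step of the free particle.
\end{lemma}

\begin{proof}
We use two known results for a measure $\mathbb P$ on a finite product space. Let $c_{nm}$ be the largest change, in total variation, of the conditional law of coordinate $n$ when coordinate $m$ alone is changed. Suppose that all row and column sums of $c$ are at most $1/2$. Let $\delta_ng$ be the oscillation of a function $g$ in coordinate $n$.
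\begin{itemize}
\item Dobrushin's comparison theorem \cite{Follmer,RvH}: if the conditional laws of coordinate $m$ under $\mathbb P$ and $\tilde{\mathbb P}$ differ by at most $b_m$, then $|\E g-\tilde\E g|\le\sum_{n,m}\delta_ng\,[(1-c)^{-1}]_{nm}\,b_m$.
\item K\"ulske's inequality \cite{Kulske}: $\mathbb P(|g-\E g|\ge r)\le2\exp\big(-c'r^2/\sum_n(\delta_ng)^2\big)$, with an absolute constant $c'>0$.
\end{itemize}

Change two steps $n<m$. By translation invariance we may hold fixed the part of the path between them. Changing step $n$ then alters a bounded number of links near that step and translates the earlier steps by a bounded vector. The resulting change $Q$ of the current is a bounded local current at step $n$, plus lattice gradients of bounded local currents at each earlier step. The change $Q'$ due to step $m$ has the same form, with later steps.

Put $r=m-n$. By Proposition \ref{prop}(a), the expression (\ref{mixed}) is at most
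\[
Ce^2\Big[r^{-19/10}+\sum_{l\ge0}(r+l)^{-29/10}+\sum_{l,l'\ge0}(r+l+l')^{-39/10}\Big]\le Ce^2r^{-19/10}
\]
in absolute value. Hence $c_{nm}\le Ce^2|n-m|^{-19/10}$. On $\Z$ we have $h_{19/10}*h_{19/10}\le Ch_{19/10}$. So for small $e$ both results apply, and $[(1-c)^{-1}]_{nm}\le Ch_{19/10}(n-m)$.

Next append any fixed path after step $L$. Use (\ref{mixed}) with $Q$ as above and $Q'$ the appended current. It shows that the conditional law of step $n$ changes by at most $Ce^2(L-n+1)^{-9/10}$. Likewise, a path attached before the first step changes it by at most $Ce^2n^{-9/10}$.

The marginal of a longer leg on a window of $L$ consecutive steps is a mixture of measures obtained in this way. For the initial window only appending is needed. The comparison theorem then shows that the laws of the initial steps form a Cauchy sequence.

For a general window, the same theorem shows that the mean of step $n$ changes by at most $Ce^2[n^{-9/10}+(L-n+1)^{-9/10}]$. Any two legs with a marked step can be placed inside a longer leg so that the marked steps coincide. Hence there is a vector $u_i$ with
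\[
|\E_{i,L}s_n-u_i|\le Ce^2\big[n^{-9/10}+(L-n+1)^{-9/10}\big].
\]
Summing gives $|\E Y_n|\le Cn^{1/10}$, and K\"ulske's inequality gives (\ref{tail}). The last assertion follows from the case $L=n=1$, where $W(J_i)=1+O(e^2)$.
\end{proof}

Writing $u_i=\sigma_i(1,v_i)$, we have $v_i=\lim_LL^{-1}\nabla_{p_i}\ln\mathcal S_{i,L}$. Thus $v_i$ is the group velocity of the fully interacting particle.

\subsection{Cancellation of the Infrared Divergences}

We now prove Theorem \ref{main}. Put $\delta=\min_{i\neq j}|u_i-u_j|$. Constants written $C_\delta$ may depend on $\delta$; the others do not. In this subsection $\E$ refers to the product of the measures $\mathbb P_{i,L}$. By definition,
\begin{equation}
\Gamma_L[O,0]=\E\big[O\exp\Xi_L\big],\qquad
\Xi_L=\ln\frac{W(\sum_iJ_i)}{\prod_iW(J_i)} . \label{Xi}
\end{equation}
Add the legs one at a time and use (\ref{mixed}) with $J=0$. This gives
\[
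\Xi_L=-e^2\sum_{i<j}(J_i,\bar\cC_jJ_j),
\]
where $\bar\cC_j$ is the average of $\cC_J$ over $J=\tau(J_1+\dots+J_{j-1})+\tau'J_j$ with $0\le\tau,\tau'\le1$. The kernel $\bar\cC_j$ depends on the paths, but it satisfies the bounds of Proposition \ref{prop} uniformly.

\emph{Step 1: comparison with straight lines.} Fix a pair $i<j$, and use unprimed and primed letters for the two legs. Let $I_{nm}$ be the pairing through $\bar\cC_j$ of the unit currents of steps $n$ and $m$. Thus $(J_i,\bar\cC_jJ_j)=q_iq_j\sum_{n,m\le L}I_{nm}$.

The vectors $u,u'$ are bounded and have time components $\pm1$. It follows that
\[
|nu-mu'|\ge c\delta(n+m).
\]
Put $D_{nm}=D(nu-mu')$. We claim that
\begin{align}
|I_{nm}-s_n\cdot D_{nm}s'_m|\le{}&C_\delta\Big[(n+m)^{-21/10}+\frac{|Y_n|+|Y'_m|}{(n+m)^3}\Big]\nonumber\\
&+Ch_2(n-m)\big[\mathbf 1_{|Y_n|>c\delta n}+\mathbf 1_{|Y'_m|>c\delta m}\big]. \label{rem}
\end{align}

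Suppose first that $|Y_n|+|Y'_m|\le\frac12|nu-mu'|$. The segment from $nu-mu'$ to $X_n-X'_m$ then stays at distance at least $c\delta(n+m)$ from the origin. Proposition \ref{prop}(b) and $|\nabla D(x)|\le C|x|^{-3}$ give the first line of (\ref{rem}).

Otherwise one of the indicators equals $1$. The two steps are separated in time by at least $|n-m|-C$, so $|I_{nm}|\le Ch_2(n-m)$ by Proposition \ref{prop}(a) and (b). In this case $|D_{nm}|\le C_\delta(n+m)^{-2}$ is absorbed by the first line. This proves (\ref{rem}).

Next, $s_n-u=Y_n-Y_{n-1}$. Summation by parts gives
\begin{align}
\sum_{n,m\le L}\big(s_n\cdot D_{nm}s'_m-u\cdot D_{nm}u'\big)
={}&\sum_{n<L,\;m\le L}Y_n\cdot(D_{nm}-D_{n+1,m})s'_m\nonumber\\
&+\sum_{n\le L,\;m<L}u\cdot(D_{nm}-D_{n,m+1})Y'_m+E_L, \label{parts}
\end{align}
with a boundary term $|E_L|\le C_\delta(|Y_L|+|Y'_L|)/L$. Each summand on the right obeys the bound in the first line of (\ref{rem}). We have obtained
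\begin{equation}
\Xi_L=-e^2\sum_{i<j}q_iq_j\sum_{n,m\le L}g_{ij}(n,m)+R_L,\qquad
g_{ij}(n,m)=u_i\cdot D(nu_i-mu_j)u_j, \label{split}
\end{equation}
where $R_L$ collects the differences in (\ref{rem}) and the right side of (\ref{parts}), multiplied by $-e^2q_iq_j$.

\emph{Step 2: the logarithm.} The function $g=g_{ij}$ is homogeneous of degree $-2$. It is smooth on the closed quadrant away from the origin. Increasing $L$ by one therefore adds to its double sum
\[
\frac1L\int_0^1\big[g(1,\tau)+g(\tau,1)\big]d\tau+O(L^{-2})
=\frac1L\int_0^\infty g(1,\tau)\,d\tau+O(L^{-2}).
\]
For the first term of $D$ we use $\int_0^\infty d\tau/(1+2\tau\cos\phi+\tau^2)=\phi/\sin\phi$. The second term contributes $-\frac{1-Z}{16\pi^2}\partial_n\partial_m\ln|nu_i-mu_j|^2$ to $g$, which integrates directly. Thus
\[
\int_0^\infty g_{ij}(1,\tau)\,d\tau=-\frac{Z\phi_{ij}\cot\phi_{ij}}{4\pi^2}+\frac{1-Z}{8\pi^2}.
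\]
Since $\sum_{i<j}q_iq_j=-N/2$, the first term of (\ref{split}) equals $-B\ln L+\text{const}+o(1)$, with $B$ given by (\ref{B}).

\emph{Step 3: convergence of the remainder.} Let $R_{L,k}$ be the part of $R_L$ with $n,m\le k$, without the boundary terms. By (\ref{tail}), $\E|Y_n|\le C\sqrt n$, and the event $|Y_n|>c\delta n$ has probability at most $C\exp(-c\delta^2n)$. So the expectation of the right side of (\ref{rem}) is dominated by a summable function of $(n,m)$, independent of $L$. Also $\E|E_L|\to0$. Therefore
\[
\lim_{k\to\infty}\ \limsup_{L\to\infty}\ \E|R_L-R_{L,k}|=0 .
\]

Fix $k$. The steps beyond the $k'$-th lie at distance at least $k'-C$ from the origin. By Proposition \ref{prop}(c), $R_{L,k}-R_{k',k}\to0$ as $k'\to\infty$, uniformly in the paths and in $L\ge k'$. The variable $R_{k',k}$ is a fixed function of finitely many steps, whose law converges by Lemma \ref{recoil}. Hence $(O,R_L)$ converges in law to a pair $(O,R_\infty)$ with $R_\infty$ finite.

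\emph{Step 4: uniform integrability.} Let $\mathcal N_i$ be the number of $n\le L$ with $|Y^i_n|>c\delta n$. Summing (\ref{rem}) gives
\[
|R_L|\le C_\delta\sum_i\Big[1+\sum_{n\le L}\frac{|Y^i_n|}{n^2}+\frac{|Y^i_L|}L\Big]+Ce^2\sum_i\mathcal N_i .
\]
The variables $|Y_n|/\sqrt n$ have uniform Gaussian tails, and $\sum n^{-3/2}<\infty$. By Jensen's inequality, every exponential moment of the bracket is bounded uniformly in $L$. Moreover, $\mathbb P(\mathcal N_i\ge n)\le C_\delta\exp(-c\delta^2n)$. If $\delta\ge C_0e$ with $C_0$ large, we conclude that
\begin{equation}
\sup_L\E\exp(2|R_L|)<\infty . \label{UI}
\end{equation}
Thus $\E[O\exp R_L]\to\E[O\exp R_\infty]$, and this limit is positive for $O=1$. By (\ref{Xi}), $L^B\Gamma_L[O,0]$ converges.

Steps 1--3 apply equally to the fixed paths in (\ref{hol}), for which $Y_n$ is bounded. The first term of (\ref{split}) is the same for them. So $L^B\cW_L[0]$ converges to some $c_0>0$. This proves the theorem for $f=0$.

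\emph{Step 5: soft photons.} Put $J=\sum_iJ_i$. By (\ref{mixed}), the source multiplies the integrand in (\ref{Xi}) by
\begin{equation}
\frac{W(J+f_L)}{W(J)}=W(f_L)\exp\big[-e^2(J,\bar\cC f_L)\big], \label{fac}
\end{equation}
where $\bar\cC$ is another average of the kernels $\cC$. For any such average, Proposition \ref{prop}(b) gives
\[
(\bar\cC f_L)(x)=L^{-1}(Df)(x/L)+O(L^{-11/10}),
\]
uniformly in $x$ and in the paths. Taylor's formula then gives $\ln W(f_L)\to-\frac12e^2(f,Df)$. We also obtain
\[
(J_i,\bar\cC f_L)=\frac{q_i}L\sum_{n\le L}s_n\cdot(Df)(X_n/L)+O(L^{-1/10}).
\]

The function $Df$ and its gradient are bounded. So the last expression is uniformly bounded. By summation by parts, it differs from $q_i\int_0^1u_i\cdot(Df)(\tau u_i)\,d\tau$ by at most
\[
C_f\Big[L^{-1/10}+\frac{|Y_L|}L+\frac1{L^2}\sum_{n\le L}|Y_n|\Big].
\]
Hence (\ref{fac}) is uniformly bounded and converges in probability to the exponential in (\ref{soft}). It has the same limit for the fixed paths. With (\ref{UI}), this proves (\ref{soft}) and (\ref{dressed}).\qed

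\subsection{Bremsstrahlung and Gauge Independence}

The bounds in Step 5 are locally uniform on finite-dimensional families of sources. By Vitali's theorem, we may differentiate the limits any number of times in $f$. The rescaled photon field around the vertex therefore has, in the limit, the moments of a Gaussian field with covariance $D$ and mean $ieDJ_{\rm cl}$. This is the Euclidean form of the leading soft-photon theorem, for any number of photons.

The dressed vertex is also the same in every covariant gauge. Take $f=0$. The determinant depends only on $dA$, so passing to gauge parameter $\xi_g$ multiplies $W(J)$ by
\[
\exp\big[-\tfrac12e^2(\xi_g-1)(d^*J,\Delta^{-2}d^*J)\big].
\]
On neutral charge distributions the kernel of $\Delta^{-2}$ is $-\ln|x|/8\pi^2+\text{const}+o(1)$. The factor thus depends only on the separations between end points, asymptotically as a product of powers.

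By (\ref{tail}), its ratio to the same factor for the fixed paths tends to $1$ in probability. This ratio is bounded outside an event of probability $C\exp(-c\delta^2L)$, and it is always bounded by a power of $L$. By (\ref{UI}), the limit (\ref{dressed}) is unchanged.

\section{The Form Factor and the Pair Threshold}

Take one incoming leg with parameter $p$ and one outgoing leg of the same species with parameter $p'$. Write $\Gamma_L(p,p')$ for $\Gamma_L[1,0]$. No condition on the velocities is needed. Applying Theorem \ref{main} three times gives
\begin{equation}
\mathsf F_L(p,p')=\frac{\Gamma_L(p,p')}{\sqrt{\Gamma_L(p,p)\,\Gamma_L(p',p')}}
=\big(c(p,p')+o(1)\big)\,L^{-\beta(\phi)},\qquad c(p,p')>0 .
\end{equation}
Here $\phi$ is the angle between $(1,v(p))$ and $(1,v(p'))$. This is (\ref{law}), for all $p,p'\in\R^3$. Since $\beta(\phi)<0$ for $0<\phi<\pi$, the undressed Euclidean form factor diverges whenever the velocities differ. The substitution $\phi=i\vartheta$ turns $\beta$ into the familiar exponent $(\alpha_R/\pi)(\vartheta\coth\vartheta-1)$ of \cite{YFS}.

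Now let the vertex create a particle and its antiparticle, with an angle $\theta=\pi-\phi$ between $u_1$ and $u_2$. Then
\begin{equation}
\beta=-\frac{\alpha_R}\pi\big[(\pi-\theta)\cot\theta+1\big]=-\frac{\alpha_R}\theta+O(\alpha_R\theta).
\end{equation}
The theorem establishes this Coulomb enhancement down to relative velocities of order $\sqrt\alpha$. In that whole range the dressed amplitude is finite and nonzero.

For orientation, a rotation-invariant mass shell of mass $m$ would give the invariant mass squared $s=4m^2\cos^2(\theta/2)$, and so $-\beta\simeq\alpha_Rm/\sqrt{4m^2-s}$. The Bohr levels of the pair lie where this quantity is a positive integer, at $\theta$ of order $\alpha$. That is outside the range of the theorem. We therefore make no claim about the positronium pole proposed in \cite{Gamboa}.

\section{Discussion of the Results}

Theorem \ref{main} gives a precise form to the idea that accumulated phases remove the infrared divergences of a vertex. A real numerical phase cannot do so, because it does not change a modulus. The phase $e(A,\sum_i\bar J_i)$ fluctuates with the photon field, and its normalized expectation carries exactly the divergence of the vertex. Both sides of this cancellation are computed from the same interacting measure.

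Two renormalizations are necessary. The charge in the angle-dependent exponent is $\alpha_R$, and the trajectories must have the velocities of the interacting particles. A dressing with any other total exponent leaves a power of $L$. All remaining effects of fermion loops and recoil enter the finite factor $\cM[O]$. As with any dressing, the normalization of this factor depends on a convention, here the lattice paths chosen in (\ref{hol}).

The result has three limitations. The bound $e_0$ depends on the electron mass in lattice units, and we do not take a continuum limit. The external momenta are Euclidean, and we do not prove that the limit continues analytically to real momenta. The electrons in loops are full Wilson fermions, but the external particles move only forward in time and have no spin coupling. Real momenta or Dirac external legs would make the path weights complex, and Lemma \ref{recoil} would then need a replacement.

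\end{document}
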